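# Equivariant resolution of threefolds in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quasi-projective threefold over an algebraically closed field of characteristic $p>0$, with an action of an arbitrary finite group, has an equivariant projective log resolution. The action may be wild, and $p$ is arbitrary.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$. Following Abramovich and Wang [AW], a $G$-stable simple normal crossings (snc) divisor is *$G$-strict* if distinct components in the same $G$-orbit are disjoint.

**Theorem 1.** *Let $X$ be a quasi-projective variety of dimension three over $k$. Let $G\subset\operatorname{Aut}_k(X)$ be a finite group and $Z\subsetneq X$ a $G$-stable closed subset. There is a $G$-equivariant projective birational morphism $r:X_1\to X$ such that:*

1. *$X_1$ is nonsingular;*
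2. *$r^{-1}(Z)$ and $r^{-1}(Z\cup\operatorname{Sing}X)$ are $G$-strict snc divisors;*
3. *$r$ is an isomorphism over $X\setminus(Z\cup\operatorname{Sing}X)$.*

In particular, every finite group of birational automorphisms of a threefold acts regularly on a nonsingular projective model. This applies to all finite subgroups of the Cremona group $\operatorname{Cr}_3(k)$.

### Previous results

In characteristic zero, [AW] gives equivariant resolution with $G$-strict boundary in every dimension. Functorial resolution is stronger [Vi, BM], and it is now known for quasi-excellent schemes of characteristic zero [Te12].

In characteristic $p$ the following is known.

- Surfaces have canonical, hence equivariant, resolutions [Li78, CJS].
- Threefolds have resolutions, by Abhyankar [Ab] for $p>5$ and by Cossart and Piltant [CP08, CP09, CP19] in general. These theorems do not give equivariance.
- If $p\nmid|G|$, the method of [AW], combined with the Cossart–Piltant theorem and Abhyankar's lemma, gives equivariant nonsingular models of threefolds. Gabber's modification theorem [IT] also requires tameness. For wild actions this method fails, because a cover branched along an snc divisor need not be toroidal.
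- Torus actions of complexity at most three are treated by Martínez-Núñez [MN].

A recent preprint [Ti] announces functorial resolution in all dimensions. I have not verified it and do not use it. The later paper [MN] lists the general problem as open.

**What is new** is Theorem 1 for groups of order divisible by $p$. Even the existence of an equivariant nonsingular projective model appears not to have been established for such groups. Thus in dimension at most three the theorem of [AW] holds with no hypothesis on the characteristic or the group. The resolution is not claimed to be functorial.

### Method

Sections 2 and 3 reduce the theorem to a local statement about purely inseparable covers $z^p=f$. They adapt Zariski's patching [Za44, CP08], the rank reduction of Novacoski and Spivakovsky [NS], and Temkin's observation in [Te13, Remark 1.3.5].

Sections 4–6 prove the local statement. In the main case we approach a valuation through a chain of invariant monomial valuations. The ingredients come from Zariski's Perron transforms [Za40], Hironaka's polygons [Hi], the Jacobian ideal as used by Giraud [Gi] and Cossart–Piltant, Moh's bound [Mo], and weighted centres as in [ATW]. The rounded slope $\gamma$ of Section 6 is in the spirit of the invariant $\gamma$ of [CP19]. We do not use the Cossart–Piltant theorem itself.

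We quote the following results.

**(T)** [Te13, Theorem 4.1.1, for one extension]. Let $E/k$ be finitely generated, $K/E$ finite, and $\nu$ a rank one valuation of $K/k$. There are a finite purely inseparable extension $L/E$ and an affine model of $E$ on which $\nu$ has a centre, such that the normalization of this model in $LK$ is smooth at the centre of $\nu$.

**(CJS)** [CJS, Theorems 0.1–0.3 and Corollary 0.4]. Let $\Sigma$ be a reduced, nowhere dense closed subscheme of dimension at most two in a regular excellent scheme $U$.

- (a) The strict transform of $\Sigma$ becomes regular after finitely many blow-ups of $U$. Each centre is regular and lies in the singular locus of the current strict transform.
- (b) There is a projective morphism $U'\to U$, an isomorphism off $\Sigma$, such that $U'$ is regular and the preimage of $\Sigma$ is an snc divisor.

Both constructions are compatible with all automorphisms of $(U,\Sigma)$.

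**(L)** [Li78; Li69, Theorem 4.1]. A normal excellent surface becomes regular after finitely many normalized blow-ups of its singular points. A proper birational morphism of regular surfaces factors through the blow-up of any point over which it is not an isomorphism.

## 2. Reduction to valuations of rank one

Let $K/k$ be a function field of dimension three with a faithful action of $G$. Valuations are trivial on $k$. A *$G$-model* is a normal projective model $M$ of $K$ on which $G$ acts. Let $\mathcal U(M)$ be the open set of valuations whose centre lies in $\operatorname{Reg}M$. A valuation is *$G$-uniformizable* if it lies in some $\mathcal U(M)$.

An equivariant projective birational morphism of quasi-projective varieties is the blow-up of a $G$-stable ideal: take any defining ideal and multiply its translates.

**Lemma 2.1.** *Let $M$ be a $G$-model and $I\ne0$ a $G$-stable ideal on $U=\operatorname{Reg}M$. Let $N\subset U$ be the locus where $I$ is not invertible. There is a $G$-model $M'\to M$, an isomorphism off $\overline N$, such that over $U$ the model $M'$ is regular and $I$ becomes invertible. Over $U$ it is a sequence of blow-ups of nonsingular centres in the successive non-invertible loci.*

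*Proof.* Write $I=\mathcal O(-D)I^\flat$ with $V(I^\flat)=N$ and $\dim N\le1$. Choose a $G$-linearized line bundle $\mathcal L$ and a finite-dimensional $G$-stable space $E$ of sections generating $(I^\flat)^2\otimes\mathcal L$. A tilde will denote base change to the function field of the affine space $E$.

The zero scheme $\Sigma\subset\tilde U$ of the generic section is stable under the diagonal action of $G$. Off $\tilde N$ it is a localization of a vector bundle over $U\setminus N$, hence regular. So $\Sigma$ is reduced. It is singular along $\tilde N$, since its equation lies in $(I^\flat)^2$.

The same holds after any sequence $U_i\to U$ of blow-ups with nonsingular centres. The strict transform of $\Sigma$ is the generic member of the moving part of the system. Its singular locus is $\tilde N_i$, where $N_i\subset U_i$ is the non-invertible locus of $I$.

Let $V_m\to\dots\to V_0=\tilde U$ be the equivariant sequence given by (CJS)(a). Call a closed point of $\tilde U_i$ *constant* if it comes from $U_i(k)$. We inductively construct $U_i$ and a $G$-stable open set $\Omega_i\subset\tilde U_i$ that contains all constant points and is identified with an open subset of $V_i$.

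The next centre meets $\Omega_i$ in a regular closed subset of $\tilde N_i\cap\Omega_i$. Its components are closed points or curves coming from $N_i$. Delete its non-constant isolated points from $\Omega_i$. What remains of the centre is $\tilde C\cap\Omega_i$ for a $G$-stable closed set $C\subset N_i$. This $C$ is nonsingular, because $\tilde C$ is regular at all constant points. Blow up $C$, and let $\Omega_{i+1}$ be the preimage of $\Omega_i$.

At the end $N_m=\emptyset$. To obtain $M'$, blow up the closures of the centres and normalize. ∎

Applying the lemma to the ideal that defines a graph, and then taking the normalized graph, gives:

**(2.2)** *Given $G$-models $M$ and $M_2$, some $G$-model $M'$ dominates both, satisfies $\mathcal U(M')\supset\mathcal U(M)$, and equals $M$ over the domain of $M\dashrightarrow M_2$.*

We also record:

**(2.3)** *For a $G$-stable $\Sigma$ in a nonsingular threefold, the divisor in (CJS)(b) can be made $G$-strict.*

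Indeed, blow up the triple points and then the strict transforms of the double curves. The components now come from points, curves or surfaces, and distinct components of the same kind are disjoint. This is the barycentric subdivision of [AW].

**Lemma 2.4.** *Let $V$ be a reduced $G$-stable closed subset of a $G$-model $M$, of pure dimension one or two, with generic points in $\operatorname{Reg}M$. There is a $G$-model $M'\to M$, an isomorphism at these generic points, that is regular along the whole strict transform of $V$. If $\dim V=1$, it can be chosen to be an isomorphism over $\operatorname{Reg}M$.*

*Proof.* We normalize only at the end. By equivariant blow-ups with centres nowhere dense in $V$, make $V$ nonsingular [CJS]. Let $\mathfrak p$ be its ideal, $h$ its codimension, and $\mathfrak a=\operatorname{Fit}_h(\mathfrak p/\mathfrak p^2)\subset\mathcal O_V$. This ideal is generically trivial.

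Blow up orbits of closed points until the pull-back of $\mathfrak a$ to the strict transform of $V$ is invertible. Since $V$ is nonsingular, the ideal of its strict transform under a point blow-up is locally generated by $\mathfrak p/t$, where $t$ is an exceptional equation. So the new conormal sheaf is a quotient of a twist of the pull-back of the old one.

Locally, therefore, the new ideal $\mathfrak p$ has generators $y_1,\dots,y_m$ with a matrix of relations modulo $\mathfrak p^2$ whose $(m-h)$-minors generate $\mathfrak a=(a)$. One of these minors generates $\mathfrak a$. After renumbering, Cramer's rule gives
$$a\Big(y_j-\sum_{i\le h}c_{ji}y_i\Big)\in\mathfrak p^2\qquad(j>h).$$
Blow up the ideal $(a)+\mathfrak p$. The strict transform of $V$ is isomorphic to $V$ and has ideal $\mathfrak p'=(y_1/a,\dots,y_m/a)$. Divide the relations by $a^2$. Nakayama's lemma then shows that $\mathfrak p'$ is locally generated by $h$ elements. Hence the ambient threefold is regular along $V$.

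If $\dim V=1$, all the centres are finite, and we omit those lying over $\operatorname{Reg}M$. ∎

**Lemma 2.5 (patching).** *Let $M_1\to M_2$ be a morphism of $G$-models and put $U=\operatorname{Reg}M_2$. Let $U_0,\Phi_0\subset U$ be $G$-stable, with $U_0$ open and $\Phi_0$ closed in $M_2$. Suppose the morphism is an isomorphism over $U_0\setminus\Phi_0$. Then there is a $G$-model $M\to M_2$, an isomorphism over $U_0$, with $\mathcal U(M)\supset\mathcal U(M_1)\cup\mathcal U(M_2)$.*

*Proof.* By (L), finitely many normalized blow-ups of the reduced singular locus make $M_1$ regular over every non-closed point of $M_2$.

Write $M_1$ as the blow-up of a $G$-stable ideal $I$, and define $I^\flat$ on $U$ as before. Let $\mathfrak q$ be the ideal of the closure of $V(I^\flat)\setminus\Phi_0$. This closure misses $U_0$. For large $m$, the ideal $I^\flat+\mathfrak q^m$ equals $I^\flat$ on $U\setminus\Phi_0$. Apply Lemma 2.1 to it. We get $M_2'\to M_2$, regular over $U$ and an isomorphism over $U_0$.

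Over the local ring of a non-closed point of $U\setminus\Phi_0$, the model $M_2'$ dominates $M_1$. Conversely $M_1$ dominates $M_2'$ there by (L), since only points where $I$ was not invertible have been blown up. So $M_1$ and $M_2'$ agree over $U\setminus T$, where $T\subset U$ is the union of $\Phi_0$ and a finite $G$-stable set. Note that $T$ is closed in $M_2$.

By (2.2) there is $M_1'\to M_2'$, an isomorphism over $U\setminus T$, with $\mathcal U(M_1')\supset\mathcal U(M_1)$. It is the blow-up of a $G$-stable ideal $I'$. Glue $I'$ over $M_2\setminus T$ to the invertible ideal $I'^{**}$ over $U$. The blow-up of the resulting ideal equals $M_1'$ over $M_2\setminus T$ and $M_2'$ over $U$. It is the required model. ∎

**Proposition 2.6.** *Theorem 1 holds if every rank one valuation of $K=k(X)$ with residue field $k$ is $G$-uniformizable.*

*Proof.* Let $\nu$ be any other nontrivial valuation. Its rank one coarsening $\nu_1$ has transcendental residue field. Choose a $G$-model on which the centre of $\nu_1$ is not closed, and use (L) to make this centre a regular point. Lemma 2.4, applied to the orbit of its closure, shows that $\nu$ is $G$-uniformizable.

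The space of valuations is quasi-compact, so finitely many sets $\mathcal U(M)$ cover it. By (2.2) and Lemma 2.5 with $U_0=\Phi_0=\emptyset$, there is a nonsingular $G$-model $M_1$.

After equivariant compactification and normalization, we may assume that $X$ is a $G$-model. By (2.2) we may assume that $M_1$ dominates $X$. Put $U_0=\operatorname{Reg}X$, and let $\Phi\subset U_0$ be the locus over which $M_1\to X$ is not an isomorphism. It has dimension at most one.

Lemma 2.4 gives $M_2\to X$, an isomorphism over $U_0$, such that the closure $\Phi_0$ of $\Phi$ in $M_2$ lies in $\operatorname{Reg}M_2$. By (2.2), we can make $M_1$ dominate $M_2$ without changing it over $U_0$. Lemma 2.5 now gives a nonsingular $G$-model that is isomorphic to $X$ over $U_0$.

Finally, apply Lemma 2.1 to the ideal of $Z$, and then (2.3) to the preimage of $Z\cup\operatorname{Sing}X$ for the original pair $(X,Z)$. ∎

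## 3. Reduction to inseparable covers

From now on $\nu$ has rank one and residue field $k$. Both $\nu$ and the action of $G$ extend uniquely to the purely inseparable extensions below.

**Proposition 3.1.** *Let $f\in K^G\setminus K^p$ and $K'=K(f^{1/p})$. If $\nu$ is $G$-uniformizable on $K$, then it is $G$-uniformizable on $K'$.*

*Proof of Theorem 1, assuming Proposition 3.1.* Apply (T) with $E=K^G$. Compactify the affine model projectively and normalize it in $LK$. This shows that $\nu$ is $G$-uniformizable on $LK$.

Choose a power $q$ of $p$ with $L\subset E^{1/q}$, and filter $E^{1/q}/L$ by extensions of degree $p$. By Proposition 3.1, $\nu$ is $G$-uniformizable on $E^{1/q}K$. This field is $K^{1/q}$, because $K/E$ is separable. The $q$-th power map is an equivariant isomorphism $K^{1/q}\to K$ that maps $k$ onto $k$ and matches the valuation rings. So $\nu$ is $G$-uniformizable on $K$, and Proposition 2.6 applies. ∎

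The rest of the paper proves Proposition 3.1.

Let $H\subset G$ be the stabilizer of the valuation ring. Being finite, it preserves $\nu$. By (2.2), choose a $G$-model $M$ on which the centre of $\nu$ is regular and distinct conjugates of $\nu$ have distinct centres. Let $(O,\mathfrak m)$ be the local ring at the centre, and $(O',\mathfrak m')$ its normalization in $K'$. Multiplying $f$ by the $p$-th power of the $H$-norm of a denominator, we may assume $f\in O^H$.

**Lemma 3.2.** *It suffices to find an $H$-stable regular local ring $R\subset K'$, dominated by $\nu$, that is a localization of $O'[b_1/b,\dots,b_s/b]$, where $b,b_i\in O'$ and $bR$ contains a power of $\mathfrak m'$.*

*Proof.* Replace $b$ by its $H$-norm, adjusting the $b_i$. The ideal $I=bR\cap O'$ is $H$-stable and contains a power of $\mathfrak m'$. Its translates define a $G$-stable ideal with finite cosupport on the normalization of $M$ in $K'$. The local ring of its blow-up at the centre of $\nu$ is a localization of $O'[I/b]$, and it equals $R$. ∎

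Let $e\le3$ be the rational rank of $\nu$. To *clean* a power series means to delete the monomials that are $p$-th powers. We write $f_c$ for the cleaned expansion of $f$ in the current coordinates.

## 4. Rational rank two or three

A *frame* is an $H$-stable regular local ring $S\subset K$, essentially of finite type over $O$ and dominated by $\nu$, with regular parameters $x_1,\dots,x_e$, together with $w$ if $e=2$. We require that:

- the values $\nu(x_i)$ are rationally independent;
- the ideals $x_iS$ are $H$-stable;
- $S[1/x_1\cdots x_e]$ is a localization of $O$.

Choose $e$ functions with independent values. Apply (2.3) to the orbit of their divisors on $\operatorname{Reg}M$, and extend the result to a $G$-model. After this change of $M$, the ring $O$ is a frame.

We use Perron's lemma [Za40]: in a finitely generated subgroup of $\mathbb R$, any finite set of positive elements lies in the $\mathbb N$-span of a basis of positive elements. All coefficients can be made positive, by adding to the set the elements $N\gamma\pm\beta_j$, for $\gamma$ in the set, $(\beta_j)$ a fixed basis and $N$ large.

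There are two operations on frames.

*Monomial step.* Choose such a basis $x'$ of the lattice of monomials in $x$, with each $x_i\in k[x']$. Localize $S[x']$ at the centre of $\nu$.

*$w$-step* (for $e=2$). The monomials in $x,w$ of value zero are the powers of some $v=w^\rho/x^m$, with $\rho\ge1$. Let $\lambda\in k^\times$ be its residue. Complete $v$ to a basis $x_1',x_2',v$ of the lattice, with $\nu(x_i')>0$ and $x_i,w\in k[x',v^{\pm1}]$. If $\rho=1$, take the $x_i'$ to be monomials in $x$. Put $w'=v-\lambda$, and let $S'$ be the localization of $S[x',v]$ at the centre of $\nu$.

Both operations give regular rings, since $S$ is essentially étale over $k[x,w]$. The first clearly gives a frame.

For the second, write $\sigma w=uw+\sum u_ix^i$ for $\sigma\in H$, a finite sum with $u\in S$ and $u_i\in S^\times$. The monomials $x^i$ have distinct values and $\nu(\sigma w)=\nu(w)$, so $\nu(x^i)\ge\nu(w)$. Choose $x'$ so that all the $x^i/w$ lie in $k[x',v^{\pm1}]$. Then each $\sigma w/w$ is a unit of $S'$, and $S'$ is a frame.

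After one $w$-step (if $e=2$) and one monomial step, we have $\mathfrak m\subset x_1\cdots x_eS$. Later steps preserve this. By a monomial step we can always arrange that $f_c$ is divisible by $x^a$, the $x$-monomial of least value occurring in it. Also $f_c=f-h^p$ for some $h\in S$, because the parameters form a $p$-basis of $S$.

For $e=2$, write $f_c=x^a(P(w)+\text{terms in }(x))$ and put $d=\operatorname{ord}P$.

**Lemma 4.1.** *There is a frame with $d\le1$.*

*Proof.* Suppose $d\ge2$. Replacing $w$ by $w-\lambda x^m$ with $0\neq m\in\mathbb N^2$ preserves $a$, $P$ and divisibility by $x^a$. As long as $\nu(w)=\nu(x^m)$ for such an $m$, use such a replacement to raise $\nu(w)$.

Let $F$ be the sum of the terms of $f_c$ of least value. Then $\deg_wF\le d$. After a $w$-step, the new $x^aP$ is obtained by expanding and cleaning $F$. If $\rho=1$, the new order $d'$ is therefore at most $\deg_wF$. There are three cases.

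*The replacements never stop.* Then $\rho=1$ at each stage and $\nu(w)\to\infty$. If $\deg_wF\ge2$, every term of $f_c$ has value at least $2\nu(w)$. For large $\nu(w)$, all partial derivatives of $f$ then have value at least $\nu(w)$. But they generate a fixed nonzero ideal of $S$. So eventually $\deg_wF\le1$, and a $w$-step gives $d'\le1$.

*They stop with $\rho=1$.* Then $\nu(w)=\nu(x^m)$, where $m$ has a negative entry. If $\deg_wF<d$, then $d'<d$. Otherwise the terms of $F$ have the form $x^{a+(d-j)m}w^j$. Divisibility by $x^a$ forces $j=d$. So $F$ is a monomial that is not a $p$-th power, and $d'\le1$.

*They stop with $\rho\ge2$.* Put $n(d)=d$ if $p\mid d$, and $n(d)=d-1$ otherwise. This is a nondecreasing function of $d$. It is the least order in $w$ of a partial derivative of $x^aP$. Some nonzero partial derivative of $F$ has $w$-degree at most $n(d)$. It is a monomial times a polynomial in $v$ of degree at most $n(d)/\rho$. So $n(d')\le n(d)/\rho<n(d)$, and $d'<d$.

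We conclude by induction on $d$. ∎

*Proof of Proposition 3.1 for $e\ge2$.* We have $f-h^p=x^au$ with $u\in S$. If $e=3$ or $d=0$, then $u$ is a unit and $a\notin p\mathbb Z^e$.

If $d=1$, take $w=u$ and make a $w$-step. This gives $f-h^p=x'^{a'}v^l$ with $(a',l)\notin p\mathbb Z^3$. Either $a'\notin p\mathbb Z^2$, or $v^l-\lambda^l$ can be taken as the parameter $w'$.

So $K'=K(z)$, where either $z^p=w$, or $z^p=x^au$ with $u$ a unit and, say, $p\nmid a_1$.

In the first case take $R=S[z]$ and $x'=x$.

In the second, replace $x_1$ by $x_1u^l$, where $la_1\equiv1\pmod p$. We may then assume $z^p=x^a$. Choose a basis $x'$ of the lattice generated by $x,z$, with positive values and $x_i\in k[x']$. Let $R$ be the localization of $S[x']$ at the centre of $\nu$. It is regular as before. It is $H$-stable because $(\sigma x_i'/x_i')^p\in S^\times$.

In both cases $R[1/x_1'\cdots x_e']$ is a localization of $O'$. So elements of $R$ have denominators in $O'$ that are units of $R$ times monomials in $x'$. Since $\mathfrak m\subset x_1'\cdots x_e'R$, Lemma 3.2 applies. ∎

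## 5. Rational rank one: discs

Assume $\nu(K^\times)\subset\mathbb Q$. From here on $X,Y,W,Z$ denote initial forms. The first three subsections apply to $(K',O')$ as well as to $(K,O)$.

### Discs and charts

Let $\eta$ be a $\mathbb Q$-valued valuation of $K$ with $0<\eta\le\nu$ on $\mathfrak m$. Put
$$A=A_\eta=\{g/h:\ g,h\in O,\ h\ne0,\ \eta(h)=\nu(h)\}.$$
This is a normal ring on which $\eta\le\nu$. Its units are the nonzero elements at which equality holds.

We call $\eta$ a *disc* if it has a *chart*. A chart is a triple $x,y,w\in A$ with
$$\eta(x)=\nu(x)>0,\qquad b:=\eta(y)<\nu(y),\qquad c:=\eta(w)<\nu(w),$$
whose initial forms $X,Y,W$ are algebraically independent, and such that $\operatorname{gr}_\eta A$ is the homogeneous localization of $\Lambda=k[X^{\pm1},Y,W]$ at $(Y,W)$.

An element of $A$ is then a unit exactly when its initial form lies outside $(Y,W)$. Homogeneous changes of the coordinates $Y,W$ lift to changes of chart.

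A disc is *invariant* if $H$ preserves $\eta$. An invariant disc of $K$ exists. Take $\eta=\nu(\mathfrak m)\operatorname{ord}_{\mathfrak m}$, where $\nu(\mathfrak m)$ is the least value on $\mathfrak m$, and regular parameters with $\nu(x)=\nu(\mathfrak m)<\nu(y),\nu(w)$.

Give $x^iy^lw^j$ the *weight* $i\nu(x)+lb+jc$. Let $\mathcal E$ be the ring of formal series in $x^{\pm1},y,w$ whose weights are bounded below. It is complete for the weight valuation.

Let $B\subset A$ be obtained from $k[x^{\pm1},y,w]$ by inverting those elements that are units of $A$. It embeds in $\mathcal E$. Since $\operatorname{gr}B=\operatorname{gr}A$ and the weights form a discrete group, $B$ is $\eta$-adically dense in $A$. So $A$ embeds isometrically in $\mathcal E$.

### Shrinking

Take rational numbers $b\le b'\le\nu(y)$ and $c\le c'\le\nu(w)$. These new weights define a monomial valuation $\eta'$ on $\mathcal E$, hence on $K$. We call it the *shrink* to $(b',c')$. We have $\eta\le\eta'\le\nu$ on $B$, and so on $A$ by density. Say that $y$ is *hit* if $b'=\nu(y)$, and likewise for $w$.

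By density, $\operatorname{gr}_{\eta'}A_{\eta'}$ is the homogeneous localization of $\Lambda$ at the *centre*, which is the kernel of $\Lambda\to\operatorname{gr}_\nu K$.

The lattice of monomials in $x$ and the hit coordinates has a basis $x',v_i$ with $\nu(x')>0$ and $\nu(v_i)=0$. Let $\lambda_i$ be the residue of $v_i$. Then $x'$, the $v_i-\lambda_i$ (of weight zero), and the coordinates that were not hit form a chart. So $\eta'$ is a disc.

When every hit coordinate has value in $\mathbb Z\nu(x)$, we may instead keep $x$ and subtract from each hit coordinate a scalar multiple of a power of $x$. The weights then remain $(b',c')$.

### Invariance

**Lemma 5.1.** *Let $\eta$ be invariant. Its shrink $\eta'$ is invariant in each of the following cases.*

- *(a) $b'-b=c'-c$. We call such a shrink homothetic.*
- *(b) $b'=b$, and for each $c''\in[c,c')$ such that the shrink to $(b,c'')$ is invariant, the initial forms of all $\sigma w$ for that shrink are divisible by $W$.*

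*Proof.* It suffices to show $\eta'(\sigma y)\ge b'$ and $\eta'(\sigma w)\ge c'$ for all $\sigma\in H$. Indeed, $\eta'=\nu$ on units of $A$, so these inequalities give $\eta'\circ\sigma\ge\eta'$ on $B$, and hence on $A$. Using $\sigma^{-1}$ gives equality.

(a) The monomials of $\sigma y$ that involve $y$ or $w$ have new weight at least $b'$. Suppose a power $x^i$ of weight less than $b'$ occurs, with $i$ minimal. Then $\nu(\sigma y)=i\nu(x)<\nu(y)$, which is impossible. The same argument applies to $w$.

(b) The condition on $y$ is clear. Let $c''\ge c$ be the least weight of a monomial free of $w$ in any $\sigma w$. If $c''<c'$, the shrink to $(b,c'')$ is invariant by the criterion above, and it violates the hypothesis. So $c''\ge c'$, as required. ∎

### The leading form

The three partial derivatives on $\mathcal E$ show that $dx,dy,dw$ is a basis of $\Omega_{K/k}$. So they preserve $K$, and they do not all kill $f$. The operators $t\partial_t$, for $t=x,y,w$, do not lower $\eta$. Hence $\eta(f-h^p)$ is bounded for $h\in A$.

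Choose $h\in A$ maximizing it. Then $F=\operatorname{in}_\eta(f-h^p)$ is not a $p$-th power. We call it the *leading form*.

Its weight is $\min_t\eta(t\partial_tf)$, and its logarithmic derivatives are the classes of the $t\partial_tf$ in that weight. The same is true of the initial form of $f_c$. So modulo $p$-th powers, $F$ is well defined and equals the initial form of $f_c$. The same argument computes the leading form of any shrink from $f_c$. In a chart we take $F$ to be cleaned.

Let $J\subset\operatorname{gr}A$ be the ideal generated by all derivatives of $F$. Let $n(\eta)$ be its order at $(Y,W)$. Both are independent of the chart. If $\eta$ is invariant, $H$ preserves $J$, because $H$ fixes $f$.

We will also need the inequality
$$\nu(\partial_tf)\ge\eta(\partial_tf).\tag{5.2}$$
To see it, note that $\partial_t$ preserves $B$, so $\partial_tf$ is an $\eta$-adic limit of elements $g_i\in B$. Write $\partial_tf=g/g'$ with $g,g'\in A$. The elements $g-g'g_i\in A$ tend to zero for $\eta$, hence for $\nu$. Now (5.2) follows from $\nu(g_i)\ge\eta(g_i)$.

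Section 6 proves the following.

**Proposition 5.3.** *There is an invariant disc of $K$ with $n(\eta)=0$.*

*Proof of Proposition 3.1 for $e=1$.* Take such a disc. After a short homothetic shrink and a linear change of chart, $F$ is a scalar multiple of either $X^a$ with $p\nmid a$, or $X^aW$. Choose $h\in A$ with $\operatorname{in}(f-h^p)=F$.

Extend $\eta$ to $K'$, and let $A'$ be the corresponding ring. The element $z=f^{1/p}-h\in A'$ has initial form $Z$ with $Z^p=F$. So $\operatorname{gr}K'=(\operatorname{gr}K)[Z]$. The ring $(\operatorname{gr}A)[Z]$ is regular, hence normal, and $A'^p\subset A$. Therefore $\operatorname{gr}A'=(\operatorname{gr}A)[Z]$.

It follows that $\eta$ is an invariant disc of $K'$. In the first case a chart is $(x',y,w)$, with $x'$ a suitable monomial in $x,z$. In the second case a chart is $(x,y,z)$.

We now work in $K'$ and make both weights zero. Shrink homothetically until a coordinate is hit. In the new chart we may assume $b=0$. If $c\notin\mathbb Z\nu(x)$, raise $c$ until it reaches $\mathbb Z\nu(x)$ or $\nu(w)$. Lemma 5.1(b) applies, since a homogeneous element of weight outside $\mathbb Z\nu(x)$ is divisible by $W$. If $w$ is hit, pass to the new chart. Otherwise divide $w$ by a power of $x$.

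We now have an invariant disc with $b=c=0$. So $\mathcal E=k[[x,y,w]][1/x]$.

Let $R$ be the localization, at the centre of $\nu$, of the normalization of $O'[x,y,w]$. It lies in $A'$, and there are local inclusions
$$k[x,y,w]_{(x,y,w)}\subset R\subset k[[x,y,w]].$$
By excellence, $\widehat R$ is a domain of dimension three. So the surjection $\widehat R\to k[[x,y,w]]$ is an isomorphism, and $R$ is regular.

Consequently $R=K'\cap k[[x,y,w]]=\{g\in A':\eta(g)\ge0\}$, which is $H$-stable. The denominators in the definition of $A'$ are units of $R$ times powers of $x$, and $\mathfrak m'\subset xR$. So Lemma 3.2 applies. ∎

## 6. Proof of Proposition 5.3

Let $n$ be the least value of $n(\eta)$ on invariant discs. **Assume $n\ge1$.** We derive a contradiction.

In this section, *chart* means a chart of an invariant disc with $n(\eta)=n$. Put $\kappa=k[X^{\pm1}]$. The letter $\alpha$ denotes a unit of $\kappa$, and $\equiv$ denotes congruence modulo $p$-th powers. All polynomials are homogeneous for the current weights.

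Degrees and orders refer to $Y,W$ only. The *$\delta$-degree* of $Y^lW^j$ is $l+\delta j$.

Let $o$ be the order of the cleaned leading form $F$, and let $F_{\rm low}$ be its part of degree $o$. If $F_{\rm low}\in\kappa[Y^p,W^p]$, then $o=n$. Otherwise $o=n+1$. In both cases $o\ge2$.

### Moves

Let $\delta\ge1$ be rational. Let $F_\delta$ be the part of $F$ of least $\delta$-degree, and call this degree $D$.

The *$\delta$-move* shrinks to $(b+t,c+\delta t)$. It stops at the first $t>0$ at which a coordinate is hit, or a monomial of $f_c$ of $\delta$-degree less than $D$ attains the weight of $F_\delta$. Before that time the leading form is $F_\delta$. At that time, in the old coordinates, it is a polynomial
$$F^*=F_\delta+(\text{terms of smaller $\delta$-degree}).$$
We only use moves with $D\ge2\delta$.

We also use the *$\infty$-move*, which raises $c$ alone until $w$ is hit or a new monomial appears in the leading form. We use it only when $F=\alpha Y^\varepsilon W^d$ with $d\ge2$, and $f_c$ has finitely many monomials below each weight. Then $F^*$ is $F$ plus a polynomial of smaller $W$-degree.

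A move is *rational* if each hit coordinate has value in $\mathbb Z\nu(x)$. We then keep $x$ and translate the hit coordinates. Otherwise the move is *ramified*.

A *substitution* is a change of chart $w\mapsto w+\varphi$, with $\varphi\in y\,k[x^{\pm1},y]$ homogeneous of weight $c$.

**Lemma 6.1.** *There is no infinite sequence of rational $\delta$-moves with fixed $\delta\le\infty$, even allowing substitutions between the moves.*

*Proof.* Let $(x,y_i,w_i)$ be the charts, $(b_i,c_i)$ their weights, and $v_i$ the weights of their leading forms. The points $(b_i,c_i)$ advance along a fixed line.

If $\delta<\infty$, then at the end of each move one of finitely many nonconstant affine functions on this line takes a value in $\mathbb Z\nu(x)$. If $\delta=\infty$, then $d!\,c_i\in\mathbb Z\nu(x)+\mathbb Zb_0$ for $i>0$. Here $D$ and $d$ do not increase along the sequence. In both cases $c_i\to\infty$. Moreover
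$$c_i-c_0\ge b_i-b_0\ge0,\qquad v_i-v_0\ge2(c_i-c_0).$$

Fix a derivation $\partial$ of $K$ with $\partial f\ne0$. Choose $C$ such that
$$\nu(\partial x/x)\ge C,\qquad\nu(\partial y_i)\ge b_0+C,\qquad\nu(\partial w_i)\ge c_0+C$$
for $i=0$. These inequalities persist for all $i$, because $y$ changes only by terms $\lambda x^s$ of weight $b_i$, and $w$ only by terms $\lambda x^sy^l$ of weight $c_i$. The chain rule and (5.2) give
$$\nu(\partial f)\ge v_i-(c_i-c_0)+C\ge v_0+(c_i-c_0)+C.$$
The right side tends to infinity, a contradiction. ∎

### Typed charts

A chart is *typed* if $F$ contains a monomial $\alpha Y^\varepsilon W^d$, its order is $o=d+\varepsilon$, and one of the following rows applies.

| Type | $d$ | $\varepsilon$ | Further conditions |
|---|---|---|---|
| A | $n+1$ | $0$ | $p\nmid d$ |
| B0 | $n$ | $0$ | $p\mid d$ |
| B1 | $n$ | $1$ | $p\mid d$, and $F$ has no monomial $X^iW^{d+1}$ |

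Type B means B0 or B1.

**Lemma 6.2.** *Starting from any chart, repeated $1$-moves lead to a first ramified move. The chart from which this move starts is typed, after possibly exchanging $y$ and $w$.*

*Proof.* These moves preserve invariance by Lemma 5.1(a). Some nonzero derivative of $F^*$ has degree at most $n$, so a rational $1$-move again gives $n(\eta)=n$. By Lemma 6.1 a ramified move occurs.

Say $y$ is hit at a value outside $\mathbb Z\nu(x)$. The centre then has a regular parameter $\pi=Y^r-\lambda X^s$ with $r\ge2$.

Let $g\ne0$ be a derivative of $F^*$ of degree at most $n$. Write $g=\pi^mg_1$ with $\pi\nmid g_1$. By minimality of $n$,
$$n\le\operatorname{ord}g\le m+\deg_Wg_1\le m+n-rm.$$
So $m=0$, and $g$ contains $W^n$.

If $o=n$, take $g=\partial_XF^*$; this gives type B0. If $o=n+1$ and $\partial_WF^*\ne0$, take this derivative; this gives type A. Otherwise take $g=\partial_YF^*$; this gives type B1. ∎

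The *slope* of a typed chart is the minimum of $(l-\varepsilon)/(d-j)$ over the monomials $X^iY^lW^j$ of $F$ with $j<d$. It is at least $1$ and lies in $\frac1{d!}\mathbb Z\cup\{\infty\}$. The chart is *prepared* if its slope $\delta$ is finite and no substitution increases it.

From a prepared chart we always make the $\delta$-move. Here $D=d\delta+\varepsilon$, and
$$F^*=\sum_{j\le d}F_jW^j,\qquad F_j\in\kappa[Y],\qquad\deg F_j\le\delta(d-j)+\varepsilon.$$
Comparing parts of top $\delta$-degree shows that
$$F^*\not\equiv F_d(W-\varphi)^d\quad\text{for }\varphi\in\kappa[Y],\ \deg\varphi\le\delta.\tag{6.3}$$
Otherwise a substitution would increase the slope.

**Lemma 6.4.** *The $\delta$-move from a prepared chart ends at an invariant disc. So does the $\infty$-move from a typed chart with $F=\alpha Y^\varepsilon W^d$.*

*Proof.* If the leading form of an invariant disc is $\alpha Y^\varepsilon W^d$, then $J=(W^n)$, so $H$ preserves $(W)$. Lemma 5.1(b) therefore settles the $\infty$-move.

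For finite $\delta$, take $t>0$ before the end of the move. The shrink to $(b+t,c+t)$ is invariant. We claim that the leading form at $(b+t,c'')$ is $\alpha Y^\varepsilon W^d$ whenever $c+t\le c''<c+\delta t$.

Monomials with $j<d$ are at least as heavy as this one at $(b+t,c+\delta t)$, so they are strictly heavier at $c''$. The other monomials with $j=d$ are strictly heavier throughout. Monomials with $j>d$ gain more weight than it does from $(b,c)$ onwards. The only exception is $X^iW^{d+1}$ in type B1, which gains at least as much and was strictly heavier at the start. This proves the claim.

By Lemma 5.1(b), the shrink to $(b+t,c+\delta t)$ is invariant. The value of each element of $K$ is continuous in $t$, so invariance passes to the end of the move. ∎

In each of these moves, $J$ contains a monic polynomial $g$ of degree $n$ in $W$:

- In type A, take $g=\partial_WF^*/(d\cdot F_d)$.
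- In type B, take $g=\theta F^*/\theta F_n$, where $\theta=X\partial_X$ if $\varepsilon=0$ and $\theta=\partial_Y$ if $\varepsilon=1$. The denominator is a unit of $\kappa$.

For finite $\delta$, the $\delta$-degree of $g$ is at most $n\delta$.

If $y$ is hit, let $r$ be the order of $\nu(y)$ modulo $\mathbb Z\nu(x)$. Otherwise put $r=1$. Let $x',y'$ be the new coordinates made from $x,y$, keeping $x$ if $r=1$.

Suppose $w$ is hit and $\nu(w)$ has order $\rho$ modulo $\mathbb Z\nu(x')$. Reducing $g$ modulo $Y'$ shows that its order at the centre is at most $n/\rho$. Hence $\rho=1$.

So the new disc again has $n(\eta)=n$, its coordinate $W'$ is a translate of $W$, and the move is ramified exactly when $r\ge2$.

### Estimates in one variable

For $0\ne P\in\kappa[Y]$, let $\operatorname{ord}P$ be its order in $Y'$. If $P$ is not a $p$-th power, let $\mu(P)$ be the order of its cleaned expansion in $X',Y'$. Let $m(P)$ be the smaller of the orders of $\partial_XP$ and $\partial_YP$.

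- **(E1)** $\mu=m$ if $p\mid\mu$, and $\mu=m+1$ otherwise.
- **(E2)** $\operatorname{ord}P$ and $m(P)$ are at most $(\deg P)/r$. If $r=1$, then $\mu(P)\le\deg P$.
- **(E3)** If $r\ge2$ and $\deg P\le E$ for a real number $E\ge2$, then $\mu(P)<E$.

The first follows by differentiating the lowest cleaned term. The second holds because the centre is cut out in $\kappa[Y]$ by a polynomial of degree $r$.

For the third, $\mu\le E/2+1$ settles the case $E>2$. If $E=\mu=2$, then $m=1$ and $r=\deg P=2$, and (E1) gives $p\ne2$. By homogeneity $P$ has only the terms $Y^2$ and $Y^0$. So $\partial_YP$ is a unit at the centre, contradicting $m=1$.

**Lemma 6.5.** *Suppose $\delta<\infty$ and $g$ is not of the form $(W-\varphi)^n$. Then there are an integer $q\ge1$, a nonzero $P\in\kappa[Y]$ with $\deg P\le\delta q$, and an integer $\mu$, such that either*

- *(i) $\mu=\operatorname{ord}P$, or*
- *(ii) $p\mid q$, $P$ is not a $p$-th power, and $\mu=\mu(P)$.*

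*They have the following property. If $g$ has $\beta$-order at least $n\beta$ in the new chart, after any substitution, then $\beta q\le\mu$.*

*Proof.* Extract $p$-th roots until $g$ is not a $p$-th power. Its degree is now some $n_1\ge2$. Write $g=\sum g_jW^j$.

If $p\nmid n_1$, translate $W$ so that $g_{n_1-1}=0$. This preserves the degree bounds. If $W'=W-\varphi'$, the coefficient of $W'^{n_1-1}$ shows that $\operatorname{ord}\varphi'\ge\beta$. Hence $\operatorname{ord}g_j\ge\beta(n_1-j)$ for all $j$. Take a nonzero $P=g_j$ with $j<n_1$, and put $q=n_1-j$.

If $p\mid n_1$, take the largest $j$ for which $g_jW^j$ is not a $p$-th power. Put $P=g_j$ and $q=n_1-j$. A translation of $W$ leaves $g_j$ unchanged if $p\nmid j$, and changes it by a $p$-th power if $p\mid j$. These two cases give (i) and (ii). ∎

### Moves of type B

Let $Q$ have degree $n$ in $W$ and leading coefficient $Q_n$. Call $Q$ *pure* if $dQ\wedge dQ_n=0$. Purity is unaffected by our coordinate changes and by cleaning. It passes from $F^*$ to $F_\delta$. It also passes from $F^*$ to the corresponding form $F'_{\delta'}$ of a new chart of type B.

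For a prepared chart of type B, let $\gamma$ be the least integer $N\ge2$ satisfying the following condition.

- In type B0: either $\delta<N$, or $\delta=N$ and $F_\delta$ is not pure.
- In type B1: either $\delta<N-1/p$, or $\delta=N-1/p$ and $F_\delta$ is pure.

The form $dF_n$ vanishes nowhere. So $\varepsilon':=\mu(F_n)$ is $0$ or $1$, and $\varepsilon'\le\varepsilon$ for a rational move. The new chart has type B$\varepsilon'$, unless $\varepsilon'=1$ and its leading form has order $n$. We call this last outcome *exceptional*.

**Lemma 6.6.** *Consider the move from a prepared chart of type B.*

1. *If $\gamma=2$, the move is rational.*
2. *If the outcome is not exceptional, the new chart can be prepared. Then $\gamma'\le\gamma$, and the inequality is strict if the move is ramified. If the move is rational and $\varepsilon'=\varepsilon$, then also $\delta'\le\delta$.*

*Proof.* Put $N=\gamma$. In the non-exceptional case, let $\delta'$ be the new slope after an arbitrary substitution. The bounds below show in particular that it attains a finite maximum.

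*Case 1: $F^*$ is not pure.* Take the largest $j$ with $d(F_jW^j)\wedge dF_n\ne0$, and put $q=n-j\ge1$. Define
$$(P,\tau)=\begin{cases}(F_j,\ 0)&\text{if }p\nmid j,\\[2pt]\big(\partial(F_n,F_j)/\partial(X,Y),\ 1\big)&\text{if }p\mid j.\end{cases}$$
Then $P\ne0$, and $p\mid q$ if $\tau=1$.

Every nonzero term $F_iW^i$ with $i>j$ has $p\mid i$ and $dF_i\wedge dF_n=0$. So translations of $W$ do not change $P$. Passing to $X',Y'$ changes it only by a unit.

Put $u=1$ if $\varepsilon=1$, and $u=-\tau$ if $\varepsilon=0$. Define $u'$ in the same way from $\varepsilon'$. We have three estimates.

- (a) $\deg P\le\delta q+u$, strictly if $F_\delta$ is pure.
- (b) $\operatorname{ord}P\ge\delta'q+u'$, strictly if $F'_{\delta'}$ is pure.
- (c) $\operatorname{ord}P\ge q+1-\tau$, also in the exceptional case.

For (a), use the degree bounds on $F_j$ and $F_n$. For (b), use that their cleaned orders in the new chart are at least $\delta'q+\varepsilon'$ and $\varepsilon'$. In each case the extreme term of $P$ is computed from $F_\delta$ or $F'_{\delta'}$, and it vanishes if that form is pure.

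For (c), use $\partial_WF^*$ if $\tau=0$, and $\partial(F_n,F^*)/\partial(X,Y)$ if $\tau=1$. This element of $J$ has order at least $n$. Its $W$-degree is $j-1+\tau$, and its leading coefficient is a nonzero scalar times $P$.

From (a) and the definition of $\gamma$ we get
$$\deg P\le Nq-\tau.\tag{6.7}$$
This is immediate if $\varepsilon=0$. If $\varepsilon=1$, then $\deg P<(N-1/p)q+1$, and (6.7) follows because $q\ge p$ when $\tau=1$.

Suppose the move is rational. If $\varepsilon'=\varepsilon$, then (a) and (b) give $\delta'\le\delta$, strictly if $F_\delta$ is pure. For $\varepsilon'=1$ this gives $\delta'<N-1/p$. For $\varepsilon'=0$, (b) and (6.7) give $\delta'\le N$, strictly if $F'_{\delta'}$ is pure. So $\gamma'\le N$.

Suppose the move is ramified. Then $\operatorname{ord}P\le(Nq-\tau)/2$. For $N=2$ this contradicts (c). For $N\ge3$, (b) gives
$$\delta'<\frac N2\le N-1-\frac1p\quad(\varepsilon'=1),\qquad\quad\delta'\le\frac N2+\frac14<N-1\quad(\varepsilon'=0).$$
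So $\gamma'\le N-1$.

*Case 2: $F^*$ is pure.* Then $dF^*=g\,dF_n$. The forms $F_\delta$ and $F'_{\delta'}$ are pure, and in particular $\delta<N$. By (6.3), Lemma 6.5 applies to $g$.

Since $g\in J$ has order at least $n$, we get $q\le\mu$. In a new typed chart, $g=\theta'F^*/\theta'F_n$ has $\delta'$-order at least $n\delta'$. So $\delta'q\le\mu$.

If the move is rational, then $\mu\le\deg P\le\delta q$. Hence $\delta'\le\delta$ and $\gamma'\le N$.

Suppose the move is ramified. We have $\deg P\le Nq-1$. In case (i) of Lemma 6.5, this gives $\mu<Nq/2$. In case (ii), it gives $m(P)\le(Nq-1)/2$.

For $N=2$, the inequality $q\le\mu$ then forces case (ii) with $\mu=m+1=q$. This contradicts (E1), because $p\mid q$.

For $N\ge3$ we obtain $\delta'\le N/2$ if $p=2$, since $q$ is even in case (ii). If $p\ge3$ we obtain $\delta'\le N/2+1/(2p)$. Both bounds are at most $N-1-1/p$. As $F'_{\delta'}$ is pure, $\gamma'\le N-1$. ∎

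**Lemma 6.8.** *If a chart has $o=n$, then $F_{\rm low}=\alpha\ell^n$ for a linear form $\ell$. In particular, its disc has a chart of type B0. An exceptional outcome has a prepared chart of type B0 with $\gamma=2$.*

*Proof.* Suppose $F_{\rm low}$ is not of this form, and make $1$-moves. A rational one leaves $F_{\rm low}$ unchanged, since terms of degree less than $n$ are excluded by minimality of $n$. By Lemma 6.2 we reach a chart of type B0 whose $1$-move is ramified. Since $F_{\rm low}$ is not a power, this chart is prepared with $\delta=1$. So $\gamma=2$, contradicting Lemma 6.6(1).

In an exceptional outcome, $F$ contains $YW^n$ but not $W^n$. So $F_{\rm low}=\alpha Y^n$. Exchange $y$ and $w$. The chart now has type B0, and $F$ contains $Y^nW$.

A substitution with a linear term gives slope $1$. Any other substitution preserves the monomial $Y^nW$, because it preserves the part of degree $n$ of $\partial_WF$. So the prepared slope is at most $n/(n-1)\le2$. If it equals $2$, then $F_\delta$ contains $Y^nW$ and is not pure. Hence $\gamma=2$. ∎

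**Lemma 6.9.** *If there is a chart of type B, there is a prepared one of type B. If there is none, there is a prepared chart of type A.*

*Proof.* A typed chart exists by Lemma 6.2. Choose one of type B if possible. Make a short homothetic shrink. Now $F$ is a polynomial of $W$-degree $d$ with leading coefficient $\alpha Y^\varepsilon$, and $f_c$ has finitely many monomials below each weight. Substitutions and $\infty$-moves preserve these properties.

Suppose the chart cannot be prepared. Choose $\delta_0$ so large that $F$ has $\delta_0$-degree at most $d\delta_0+\varepsilon$. Some substitution makes the slope exceed $\delta_0$. So does its truncation to degree at most $\delta_0$. The truncated substitution preserves the degree bound, and so it makes $F=\alpha Y^\varepsilon W^d$.

Now make the $\infty$-move. It is rational, because $y$ is not hit. Its outcome has the same type, or else its order has dropped from $n+1$ to $n$. In type B1 such a drop is exceptional, and Lemma 6.8 gives a prepared chart. In type A it would give a chart of type B, contrary to our choice.

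By Lemma 6.1 this process stops, and it stops at a prepared chart. ∎

### There is no chart of type B

Otherwise, start from a prepared chart of type B, and alternate moves and preparations. After an exceptional outcome, use Lemma 6.8.

By Lemma 6.6, $\gamma$ never increases, and it drops at every ramified move. So eventually all moves are rational. From then on $\varepsilon$ cannot increase, and an exceptional outcome lowers it. So $\varepsilon$ is eventually constant.

After that $\delta$ is nonincreasing in the discrete set $\frac1{n!}\mathbb Z\cap[1,\infty)$. It is therefore eventually constant, contradicting Lemma 6.1.

### The final contradiction

By Lemma 6.8, every chart now has $o=n+1$. By Lemma 6.9 there is a prepared chart of type A. Its move again gives a chart of type A. Let $\delta'$ be the new slope after any substitution. We claim that $\delta'\le\delta$, strictly if the move is ramified.

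The polynomial $g$ is a unit times $\partial_WF^*$, so it has $\delta'$-order at least $n\delta'$. If it is not of the form $(W-\varphi)^n$, the claim follows from Lemma 6.5, (E2) and (E3).

Suppose instead that $g=\tilde W^n$, with $\tilde W=W-\varphi$. Then
$$F^*=\alpha\tilde W^d+\sum_{p\mid j,\ j<d}P_j\tilde W^j,\qquad\deg P_j\le\delta(d-j).$$
By (6.3), some $P_j$ is not a $p$-th power. Take the least such $j$ and put $q=d-j$.

The element $\tilde W$ has $\delta'$-order at least $\delta'$. So it can replace $W'$ in defining the $\delta'$-order. Therefore $\delta'q\le\mu(P_j)$. The claim follows from (E2) and (E3), unless the move is ramified and $\delta q<2$.

In that remaining case $q=1$ and $j=n$. Thus $p\mid n$, $\deg P_n\le1$ and $\mu(P_n)=1$. We have
$$F^*\equiv\tilde W^n(\alpha\tilde W+P_n).$$
So the new $F_{\rm low}$ is $\ell^n\ell'$, for independent linear forms $\ell,\ell'$. Taking these as coordinates gives a chart of type B1, which we have excluded. This proves the claim.

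We can therefore alternate moves and preparations indefinitely in type A. The slope is nonincreasing in a discrete set bounded below, and it drops at each ramified move. So eventually all moves are rational with the same $\delta$, contradicting Lemma 6.1.

Hence $n=0$. This proves Proposition 5.3, and with it Proposition 3.1 and Theorem 1. ∎
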